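\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newenvironment{proof}{{\bf Proof}.\ }{\hfill $\square$}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{The sharp exponent of enstrophy growth \\
in forced Navier--Stokes flows of bounded speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study smooth periodic solutions of the three-dimensional Navier--Stokes equations whose
initial enstrophy and squared speed do not exceed a large number $\E$. The energy method bounds
their enstrophy by $\E^2$, whereas Kolmogorov's scaling and the Burgers equation suggest $\E^{3/2}$.
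We prove that the exponent $2$ is sharp for a generic smooth force. Moreover, every smooth force,
including zero, has a perturbation smaller than all powers of $\E^{-1}$ for which the enstrophy
reaches $\E^{2-\varepsilon}$.
\end{abstract}

\vspace{1cm}

How much can a viscous incompressible flow amplify its enstrophy? Lu and Doering \cite{LD}
studied the instantaneous growth rate, and the question over finite time intervals is surveyed in
\cite{Protas}. For the viscous Burgers equation with large initial enstrophy $\E$, the answer is $\E^{3/2}$.
This rate was found numerically by Ayala and Protas \cite{AP}, attained by the solutions of
Pelinovsky \cite{Pel}, and proved to be an upper bound by Albritton and De Nitti \cite{AD}.
Kang, Yun and Protas \cite{KYP} observed the same rate in numerically optimized
three-dimensional Navier--Stokes flows.

Without a restriction on the velocity, the three-dimensional question contains the regularity problem.
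Blow-up with a smooth force was constructed in \cite{OpenAI} (see also \cite{LR}), and blow-up without
a force has been announced in \cite{AB2}. The velocity of such solutions is unbounded, so they do not
tell how much enstrophy a flow of a given speed can produce. In the Burgers equation
the speed is controlled by the maximum principle. We impose the same control on Navier--Stokes flows
and ask whether the $3/2$ law then holds.

Consider the Cauchy problem
\begin{equation}
\label{NS}
u_t+u\cdot\nabla u+\nabla\mathsf{p}=\Delta u+f,\qquad \nabla\cdot u=0,\qquad u|_{t=0}=u_0
\end{equation}
on the torus $\T^3=(\mathbb{R}/2\pi\mathbb{Z})^3$ with normalized measure, where $f$ belongs to the
Fr\'echet space $\mathcal{F}=C^\infty([0,1]\times\T^3;\mathbb{R}^3)$. The enstrophy is
$E(u)=\frac12\|\nabla u\|_{L^2}^2$. For $\E\geq1$, let $E_*(\E,f)$ be the supremum of $E(u(T))$
over all $T\leq1$ and all smooth solutions on $[0,T]$ such that
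\begin{equation}
\label{class}
E(u_0)\leq\E,\qquad \sup_{[0,T]\times\T^3}|u|^2\leq\E.
\end{equation}
These solutions satisfy $2E\leq\E^{1/2}\|\Delta u\|_{L^2}$, and therefore
$$
\frac{dE}{dt}\leq-\frac12\|\Delta u\|_{L^2}^2+\|u\cdot\nabla u\|_{L^2}^2+\|f\|_{L^2}^2
\leq-\frac{2E}{\E}\,(E-\E^2)+\|f\|_{L^\infty}^2.
$$
This gives the elementary bound
\begin{equation}
\label{upper}
E_*(\E,f)\leq\E^2+\|f\|_{L^\infty}^2.
\end{equation}

For a flow with speed $U$, length scale $L$ and viscosity $\nu$, bound (\ref{upper}) limits the
dissipation rate by $U^4/\nu$. Kolmogorov's rate $U^3/L$ corresponds to $\E^{3/2}$. It is known to bound
long-time averages of body-forced flows \cite{DF}. It is thus natural to ask whether the exponent
in (\ref{upper}) can be lowered to $3/2$, or lowered at all. To our knowledge, this question goes back to
Tao's discussion of Kolmogorov's law \cite{Tao}. The following theorem shows that the answer
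for (\ref{NS}) is negative.

\begin{theorem}
\label{main}
{\rm (a)} Let $f\in\mathcal{F}$ and $\varepsilon>0$. For all large $\E$ there are $f_\E\in\mathcal{F}$ with
\begin{equation}
\label{force}
\|f_\E-f\|_{C^m}\leq C_m\E^{-m}\quad\mbox{for every }m\geq0,
\end{equation}
and smooth solutions of (\ref{NS}) with force $f_\E$ that satisfy (\ref{class}) and
$$
E(u(T))\geq\E^{2-\varepsilon},\qquad T\leq\E^{-1/2+\varepsilon}.
$$
{\rm (b)} For every $f$ in a dense $G_\delta$ subset of $\mathcal{F}$,
$$
\limsup_{\E\to\infty}\frac{\log E_*(\E,f)}{\log\E}=2.
$$
\end{theorem}

The force in (b) is independent of $\E$ and can be arbitrarily small. We do not determine
the exponent when the force is exactly zero. However, (a) with $f=0$ excludes any improvement of
the exponent that survives a force smaller than all powers of $\E^{-1}$ in every $C^m$ norm.

The solutions in (a) satisfy $|\nabla u(T)|\geq\E^{1-\varepsilon}$ on a set whose measure is bounded
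below independently of $\E$. They are obtained by repeating a cycle of two instabilities. First, a shear
flow $a\sin(Kx_2)e_1$ is bent by the long-wave instability of Meshalkin and Sinai \cite{MS}. Next,
the bent flow undergoes a centrifugal instability of G\"ortler type, whose growth rate does not depend on
the spanwise wave number (see \cite{LH} for such short-wave instabilities). The outcome is a shear flow
$a'\sin(K'x_3)e_1$ on a fixed fraction of the volume. The main point is that the loss $a/a'$ can be
an arbitrarily small power of the gain $K'/K$.

Several ingredients come from earlier work. Amplifying each layer of oscillations by the preceding
ones, with the error assigned to the force, is the strategy of C\'ordoba and Mart\'inez-Zoroa
\cite{CM1,CM2}, developed further in \cite{AB1}. Waves seeded by a very small force are also used in \cite{OpenAI}.
Approximate solutions of high order were built from unstable modes by Grenier \cite{Grenier}.
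Oscillations of large amplitude with an unknown phase appear in \cite{MPP,Cheverry}.
We prove below everything that we need from these methods.

\medskip

We turn to the proof of Theorem \ref{main}. Fix $n\geq1$ and let $b\to\infty$ through the integers.
Constants may depend on $n$ and $f$ but not on $b$. For $0\leq j\leq n$, put
$$
\delta_j=b^{-4^{n-j}},\quad a_j=\prod_{i<j}\delta_i^7,\quad M=\delta_0^{-32},\quad
\Lambda_j=M^{j+1},\quad K_j=M^{j+2},\quad \nu=M^{-n-4}.
$$
Thus $\delta_{j+1}^4=\delta_j$, $\Lambda_{j+1}=K_j$, and $\delta_0^{10}\leq a_j\leq1$.
We drop the index $j$ when it is fixed, and we set
$$
k=\delta^4K\in\mathbb{N},\qquad \lambda=ak/\delta=a\delta^3K.
$$
Since $a^2\delta^4M\geq\delta^{-8}$, we have for $j<n$
\begin{equation}
\label{small}
\frac{\Lambda}{a^2k}\leq\delta^8,\qquad \frac{\nu M^2K^2}{a^2k}\leq\delta^8.
\end{equation}
As in \cite{Pel,AD}, we treat large enstrophy as small viscosity. If $u$ solves
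\begin{equation}
\label{NSnu}
u_t+u\cdot\nabla u+\nabla\mathsf{p}=\nu\Delta u+g,\qquad\nabla\cdot u=0,\qquad -1/M\leq t\leq0,
\end{equation}
with $g(t,x)=\nu^2f(\nu(t+1/M),x)$, then $\nu^{-1}u(t/\nu-1/M,x)$ solves (\ref{NS}) on $[0,\nu/M]$.

At each stage we name a list of {\em scaled derivatives}. For a family of smooth functions indexed by $b$,
we write $F=\OO(X)$ if $\sup|\p F|\leq C_{\eta,\p}\,b^\eta X$ for every $\eta>0$ and every finite product $\p$
of scaled derivatives, including the empty one. In particular, powers of $\log b$ are $\OO(1)$.
We call $F$ {\em negligible} and write $F\approx0$ if $F=\OO(b^{-m})$ for all $m$. This notion does not
depend on the list, because all scale factors are powers of $b$. The variables $\theta,\sigma,\omega$ are
$2\pi$-periodic angles, $\av{\cdot}_\theta$ is the mean in $\theta$, and $\p_\theta^{-1}$ is the
primitive with zero mean.

Let $Z=(U,W,P,Q,\phi)$ be a function of $(t,x,\theta)$, where $U$ is a vector field, $P$ and $\phi$
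do not depend on $\theta$, and $U,W,P,Q,\phi-x_2$ are periodic in $x$. Define $N=(N_1,N_2,N_3)$ by
\begin{align*}
N_1(Z)&=\p_tU+U\cdot\nabla U+W\p_\theta U+\nabla P+\nabla\phi\,\p_\theta Q+K^{-1}\nabla Q\\
&\qquad-\nu(\nabla+K\nabla\phi\,\p_\theta)^2U-g,\\
N_2(Z)&=\nabla\cdot U+\p_\theta W,\\
N_3(Z)&=\p_t\phi+U\cdot\nabla\phi-W/K.
\end{align*}
The flow {\em represented} by $Z$ is $u=U$, $\mathsf{p}=P+Q/K$, evaluated at $\theta=K\phi$.
By the chain rule, its errors in the two equations (\ref{NSnu}) are
\begin{equation}
\label{errors}
N_1+KN_3\,\p_\theta U\qquad\mbox{and}\qquad N_2+K\p_\theta N_3.
\end{equation}

We call $Z$ a {\em layer of generation $j$} if it is defined for $-1/\Lambda\leq t\leq0$, satisfies
$N(Z)\approx0$, and has the following properties for the scaled derivatives
$\Lambda^{-1}\p_t,\Lambda^{-1}\nabla,\p_\theta$:
\begin{gather}
\label{layer1}
U,\ \p_t\phi,\ \nabla\phi=\OO(1),\quad \p_\theta U=\OO(a),\quad W,\ Q=\OO(\Lambda),\quad |U|\leq1+o(1),\\
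\label{layer2}
\p_\theta U|_{t=0}=a\left(\chi\cos\theta\,e_1+\OO(\delta^4)\right),\qquad
\nabla\phi|_{t=0}=e_2+\OO(\delta^4).
\end{gather}
Here $\chi(x)=\OO(1)$ equals $1$ on a union of disjoint coordinate cubes with side $c/\Lambda$ and
total measure at least $c$, for some $c>0$. For odd $j$ the roles of $x_2$ and $x_3$ are interchanged.
We write the arguments for even $j$.

All corrections are obtained from the next proposition. Let $s\in[-\ell,0]$, where $\ell=1$ or
$\ell=(\log b)^2$, and let $\p_s$ be one of the scaled derivatives. Let $\X$ and $\Y$ be spaces of
vector-valued families $z$ with $e^{-s/2}z=\OO(1)$, subject to linear side conditions imposed for each $b$ and $s$.

\begin{proposition}
\label{iteration}
Let $L:\X\to\Y$ be a linear differential operator with $\OO(1)$ coefficients and a linear right inverse.
Let $\kappa$ be a negative power of $b$ and let $d\geq1$. Let $R(z)$ be a fixed finite sum of monomials
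in $z$ and its scaled derivatives, possibly averaged over an angle, in which the monomials of
degree $i\geq0$ have coefficients $\OO(\kappa^{1-d(i-1)})$. Assume that $R(z)$ satisfies the side
conditions of $\Y$ whenever $z$ satisfies those of $\X$. If $z_0\in\kappa^d\X$ and $Lz_0=0$, then there
is $z\in\X$ with
$$
z=z_0+\OO(\kappa^{d+1}),\qquad Lz+R(z)\approx0.
$$
If $\ell=(\log b)^2$ and $R(0)=0$, we may take $z=0$ for $s\leq1-\ell$.
\end{proposition}

\begin{proof}
Put $z_{i+1}=z_0-L^{-1}R(z_i)$. The assumptions give $R(z_0)\in\kappa^{d+1}\Y$. They also give
$R(z)-R(z')\in\kappa^{m+1}\Y$ whenever $z,z'\in\kappa^d\X$ and $z-z'\in\kappa^m\X$. By induction, for $i\geq1$,
$$
z_i-z_{i-1}\in\kappa^{d+i}\X,\qquad Lz_i+R(z_i)=R(z_i)-R(z_{i-1})\in\kappa^{d+i+1}\Y.
$$
Hence there is an increasing sequence $b_i\to\infty$ such that, for $b\geq b_i$, the scaled derivatives
of order at most $i$ of $z_i-z_1$ and of $Lz_i+R(z_i)$ are bounded by $\kappa^{d+1}e^{s/2}$ and $\kappa^i$,
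respectively. Take $z=z_i$ for $b_i\leq b<b_{i+1}$. If $\ell=(\log b)^2$, then $z$ is negligible on
$[-\ell,2-\ell]$ because of the weight. Multiplying it by a cutoff in $s+\ell$ proves the last claim.
\end{proof}

\medskip

Three operations preserve the condition $e^{-s/2}F=\OO(1)$. The first is $JF=\int_{-\ell}^sF\,ds'$.
The second is the solution operator
\begin{equation}
\label{Green}
y(s)=-\frac1{2\rho}\int_{-\ell}^0e^{-\rho|s-s'|}F(s')\,ds'\qquad\mbox{for}\qquad \p_s^2y-\rho^2y=F,
\end{equation}
where $\rho\geq1/\sqrt2>1/2$ is a constant or a fixed smooth function of the angles. The third is the Leray
projector $\mathbb{P}$ in $x$. Indeed, it commutes with derivatives and is bounded on every H\"older
space $C^\eta$, $0<\eta<1$, so it costs only a factor $\Lambda^\eta$.

We also use a transport estimate. Let $Y$ be a combination of the spatial and angular scaled derivatives
with real $\OO(1)$ coefficients, and let $\kappa$ be a negative power of $b$. Then
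\begin{equation}
\label{transport}
(\p_s+\kappa Y)y=\OO(X),\quad y|_{s=0}=0\qquad\Rightarrow\qquad y=\OO(X).
\end{equation}
This follows by differentiating the equation and applying Gronwall's inequality along characteristics,
since $\kappa\ell b^\eta\to0$ for small $\eta$.

The first linear operator acts on $z=(v,w,p,\Gamma,q,h)$, a function of $(s,x,\sigma,\theta)$ with
vector components $v$ and $\Gamma$:
$$
L_0z=\left(\p_sv+e_1\p_\sigma p+\Gamma+e_2\p_\theta q,\ \ \p_\sigma v_1+\p_\theta w,\ \ \p_sh+v_2\right).
$$
The side conditions on $z$ and on the right-hand side $(F,G,H)$ are
\begin{equation}
\label{side}
\begin{gathered}
\p_\theta p=\p_\theta h=0,\qquad \Gamma\mbox{ is the gradient of a periodic function of }(s,x),\\
\nabla\cdot\av{v}_{\sigma\theta}=0,\qquad \av{G}_{\sigma\theta}=0.
\end{gathered}
\end{equation}

\begin{lemma}
\label{lemma-L0}
Under conditions (\ref{side}), $L_0:\X\to\Y$ has a linear right inverse. If $(F,G,H)$ does not
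depend on $\sigma$, neither does the solution, and then $p=0$ and $w=\p_\theta^{-1}G$.
\end{lemma}

\begin{proof}
Put $\Gamma=(I-\mathbb{P})\av{F}_{\sigma\theta}$ and $v^\circ=J(F-\Gamma)$. Then define
\begin{align*}
v_1&=v_1^\circ-\av{v_1^\circ}_\theta+\av{v_1^\circ}_{\sigma\theta}+\p_\sigma^{-1}\av{G}_\theta,
& p&=\p_\sigma^{-1}\p_s(v_1^\circ-v_1),\\
v_2&=\av{v_2^\circ}_\theta+H-\av{H}_\theta,\qquad v_3=v_3^\circ,
& q&=\p_\theta^{-1}\p_s(v_2^\circ-v_2),\\
w&=\p_\theta^{-1}(G-\p_\sigma v_1), & h&=J\av{H-v_2}_\theta.
\end{align*}
Each angular primitive is applied to a function with zero mean, and
$\av{v}_{\sigma\theta}=J\mathbb{P}\av{F}_{\sigma\theta}$ is divergence free. Substitution gives $L_0z=(F,G,H)$.
\end{proof}

\begin{lemma}
\label{lemma-start}
There is a layer of generation $0$ whose flow satisfies $|\nabla u|\leq(1+o(1))M^2$.
\end{lemma}

\begin{proof}
Here $a=1$, $\Lambda=M$ and $K=M^2$. Take $s=Mt$, $\ell=1$, the scaled derivatives $\p_s,\nabla,\p_\theta$,
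and unknowns independent of $\sigma$. Put
$$
Z=\left(\sin\theta\,e_1+v,\ M^{1/2}w,\ M\Pi,\ Mq,\ x_2+h/M\right),\qquad\Gamma=\nabla\Pi.
$$
Then $(M^{-1}N_1,M^{-1/2}N_2,N_3)=L_0z+R(z)$. Since $\nu K^2\leq1$ and $g=\OO(1)$, the constant term of $R$
is $\OO(M^{-1})$ and all its other coefficients are $\OO(M^{-1/2})$. The second component of $R$ is
$M^{-1/2}\nabla\cdot v$, which has zero angular mean. Proposition \ref{iteration} with $\kappa=M^{-1/2}$,
$d=1$ and $z_0=0$ gives $z=\OO(M^{-1})$. All the claims follow, with $\chi=1$.
\end{proof}

\medskip

Now let $Z$ be a layer of generation $j<n$. Our first task is to bend it. Take $\ell=(\log b)^2$,
$s=akt\in[-\ell,0]$, and the scaled derivatives $\p_s,\Lambda^{-1}\nabla,\p_\sigma,\p_\theta$.
Put $\bar U=\av{U}_\theta$ and $B=(U-\bar U)/a$. By (\ref{small}) we have $\Lambda|t|\leq\ell\delta^8$,
so (\ref{layer1}) and (\ref{layer2}) imply on this whole interval that
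\begin{equation}
\label{frozen}
B=\chi\sin\theta\,e_1+\OO(\delta^4),\qquad\nabla\phi=e_2+\OO(\delta^4).
\end{equation}
Let $\psi_i$ solve $(\p_t+\bar U\cdot\nabla)\psi_i=0$ with $\psi_i|_{t=0}=x_i$. Estimate (\ref{transport})
gives $\psi_i-x_i=\OO(1/(ak))$. Therefore $\nabla\psi_i=e_i+\OO(\delta^8)$ and $\p_t\psi_i=\OO(1)$.

The angle $\sigma$ stands for $k\psi_1$. On functions that depend on $\sigma$, the operators
$\nabla$ and $\p_t+\bar U\cdot\nabla$ in the definition of $N$ are accordingly replaced by $kD$ and $akD_s$, where
$$
D=\nabla\psi_1\,\p_\sigma+k^{-1}\nabla,\qquad D_s=\p_s+(ak)^{-1}\bar U\cdot\nabla.
$$
These differ from $e_1\p_\sigma$ and $\p_s$ by scaled derivatives with $\OO(\delta^8)$ coefficients. Put
$$
Z[z]=Z+\left(av,\ akw,\ a^2(p+\Pi),\ a^2kq,\ h/k\right),\qquad\Gamma=k^{-1}\nabla\Pi,
$$
where $\Pi(s,x)$ has zero mean in $x$. The three components of $N(Z[z])-N(Z)$, divided by
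$a^2k$, $ak$ and $a$, are
\begin{equation}
\label{S}
\begin{aligned}
S_1(z)&=D_sv+(B+v)\cdot Dv+w\,\p_\theta(B+v)+Dp+\Gamma+(\nabla\phi+Dh)\p_\theta q\\
&\qquad+\delta^4Dq+\frac{v\cdot\nabla U+W\p_\theta v}{ak}+\frac{\p_\theta Q}{a^2k}Dh
-\frac{\nu K^2}{a^2k}\mathcal{V},\\
S_2(z)&=D\cdot v+\p_\theta w,\\
S_3(z)&=D_sh+(B+v)\cdot Dh+v\cdot\nabla\phi-\delta^4w,
\end{aligned}
\end{equation}
where
$$
\mathcal{V}=\left(\delta^4D+(\nabla\phi+Dh)\p_\theta\right)^2(U+av)-\left(\delta^4D+\nabla\phi\,\p_\theta\right)^2U.
$$

Choose $\chi_1(x)=\OO(1)$, supported in the cubes of the layer and equal to $1$ on the concentric cubes
of half the side. To (\ref{side}) we add the condition that $z$ and $(F,G,H)$ do not depend on $\sigma$
for $x\notin\operatorname{supp}\chi_1$. On such functions $\chi\p_\sigma=\p_\sigma$.
Put $A=\p_s+\sin\theta\,\p_\sigma$ and
$$
L_1z=\left(Av+\chi w\cos\theta\,e_1+e_1\p_\sigma p+\Gamma+e_2\p_\theta q,\ \
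\p_\sigma v_1+\p_\theta w,\ \ Ah+v_2\right).
$$

\begin{lemma}
\label{lemma-L1}
Under these side conditions, $L_1:\X\to\Y$ has a linear right inverse.
\end{lemma}

\begin{proof}
Expand in Fourier modes $e^{im\sigma}$. For $m=0$, apply Lemma \ref{lemma-L0} with $F$ replaced by
$F-\chi\cos\theta\,(\p_\theta^{-1}G)e_1$.

For $m\neq0$ we have $\chi=1$ on the support of the data, $\Gamma=0$ and $A=\p_s+im\sin\theta$.
We solve the equations at each fixed $x$, so supports are preserved. Every estimate below loses at most
a power of $|m|\ell$. This is harmless because all $\sigma$-derivatives of the data are controlled.

The equation $Av_3=F_3$ is solved by Duhamel's formula, whose kernel $e^{-im(s-s')\sin\theta}$ has modulus one.
Next put $v_2=H-Ah$. The equation $\p_\theta q=F_2-Av_2$ can be solved exactly when its right-hand side has
zero mean in $\theta$, that is, when
$$
\p_s^2h-\tfrac12m^2h=\av{AH-F_2}_\theta.
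$$
We solve this equation by (\ref{Green}).

Finally, take $\av{w}_\theta=0$ and put $v_1=(G-\p_\theta w)/(im)$. The equation $Av_1+w\cos\theta+imp=F_1$
determines a function $p$ independent of $\theta$ exactly when $y=\p_\theta^2w$ satisfies
$$
\p_sy+im\sin\theta\,\mathcal{S}y=r,\qquad \mathcal{S}=1+\p_\theta^{-2},\qquad r=\p_\theta(AG-imF_1).
$$
The operator $\mathcal{S}$ multiplies $e^{il\theta}$, $l\neq0$, by $1-l^{-2}\in[0,1]$. It annihilates the modes
$l=\pm1$, so $\sin\theta\,\mathcal{S}$ is a bounded operator on the functions in $L^2_\theta$ with zero mean.
Solve with $y|_{s=-\ell}=0$. Pairing the equation with $\mathcal{S}y$, which is the classical
energy--enstrophy identity for this shear flow, gives
$\p_s(y,\mathcal{S}y)=2\operatorname{Re}(r,\mathcal{S}y)$. Hence, in $L^2_\theta$,
$$
\|\mathcal{S}y\|\leq\|\mathcal{S}^{1/2}y\|\leq J\|r\|,\qquad \|y\|\leq J\|r\|+|m|J^2\|r\|.
$$
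Higher $\theta$-derivatives are bounded inductively by Duhamel's formula for
$Ay=r-im\sin\theta\,\p_\theta^{-2}y$. Derivatives in $x$ commute with all the solution operators, and
derivatives in $s$ are read from the equations.
\end{proof}

\medskip

The growing mode $z_0$ of $L_1$ is defined by
\begin{equation}
\label{mode}
h_0=\delta^2\chi_1(x)e^{s/\sqrt2}\cos\sigma,\qquad v_0=-(Ah_0)e_2,\qquad q_0=\p_\theta^{-1}A^2h_0,
\end{equation}
with the other components equal to zero. Note that $\av{A^2h_0}_\theta=0$ and $L_1z_0=0$.

\begin{lemma}
\label{lemma-bend}
There is $z_*=z_0+\OO(\delta^4)$, vanishing for $s\leq1-\ell$, such that $Z_*=Z[z_*]$ satisfies $N(Z_*)\approx0$.
\end{lemma}

\begin{proof}
By (\ref{small}), (\ref{frozen}) and (\ref{S}), the polynomial $R=S-L_1$ has no constant term,
its linear coefficients are $\OO(\delta^4)$, and its other coefficients are $\OO(1)$.
The coefficients do not depend on $\sigma$, so $R$ respects the support condition. The angular mean
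of its second component is $k^{-1}\nabla\cdot\av{v}_{\sigma\theta}=0$. We apply Proposition \ref{iteration}
with $\kappa=\delta^2$ and $d=1$.
\end{proof}

\begin{remark}
The sheets of the layer are displaced by about $\delta^2/k=\delta^{-2}/K$, which is much more than their spacing.
This is why the phase must be one of the unknowns. It is also why the second instability, whose rate is
$\lambda=ak/\delta$, can develop while the bending hardly changes.
\end{remark}

\begin{lemma}
\label{lemma-next}
There is $Z'$, defined for $-\ell/\lambda\leq t\leq0$, which satisfies $N(Z')\approx0$ and (\ref{layer1}) on this
interval with the parameters of generation $j+1$, and whose restriction to $[-1/K,0]$ is a layer of generation $j+1$.
For $t\leq(1-\ell)/\lambda$ it represents the same flow as $Z_*$.
\end{lemma}

\begin{proof}
Put $\tau=\lambda t=s/\delta\in[-\ell,0]$. The scaled derivatives are now
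$\p_\tau$, $\Lambda^{-1}\nabla$, $\p_\sigma$, $\p_\theta$, $\p_\omega$. The variable $\tau$ replaces $s$ in $L_0$, in the
weight and in Proposition \ref{iteration}.

We first describe the bent layer. Its phase gradient, full gradient and material derivative are
\begin{gather*}
\xi=\nabla\phi+Dh_*,\qquad \bD_*=kD+K\xi\,\p_\theta,\\
\bT_*=ak\left(D_s+(B+v_*)\cdot D\right)+W_*\p_\theta=\lambda(\p_\tau+\delta Y),
\end{gather*}
where $Y$ is as in (\ref{transport}). From (\ref{frozen}), (\ref{mode}) and Lemma \ref{lemma-bend} we obtain,
for any vector $V$,
\begin{equation}
\label{bent}
\begin{aligned}
\xi&=e_2+(\p_\sigma h_0)e_1+\OO(\delta^4),\\
\p_\theta U_*&=a\left(\chi\cos\theta\,e_1-\cos\theta\,(\p_\sigma h_0)e_2+\OO(\delta^4)\right),\\
\bT_*\xi&=ak\left((A\p_\sigma h_0)e_1+\OO(\delta^4)\right),\\
V\cdot kDU_*&=-ak\left(V_1(A\p_\sigma h_0)e_2+\OO(\delta^4)V\right).
\end{aligned}
\end{equation}
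Since $\chi h_0=h_0$, the first two lines give $\xi\cdot\p_\theta U_*=\OO(a\delta^4)$.
Since $e^{s/\sqrt2}=1+\OO(\delta)$ on the present interval,
\begin{equation}
\label{mu}
-2A\p_\sigma h_0=\delta^2\left(\chi_1\mu+\OO(\delta)\right),\qquad
\mu=\sqrt2\sin\sigma+2\sin\theta\cos\sigma.
\end{equation}

Let $\Phi_*$ solve $\bT_*\Phi_*=0$ with $\Phi_*|_{t=0}=x_3$. We have
$\bT_*\psi_3=a(B+v_*)\cdot\nabla\psi_3=\OO(a\delta^4)$. By (\ref{transport}) and $a\delta^4/\lambda=\delta/K$,
\begin{equation}
\label{Xi}
\Phi_*=\psi_3+\OO(\delta/K),\qquad \Xi:=\bD_*\Phi_*=e_3+\OO(\delta)\,\xi+\OO(\delta^5),
\end{equation}
where the coefficient of $\xi$ is a scalar.

Next we introduce the unknowns. Those independent of $\omega$ are $(v,w,p,\Gamma,q,h)$, subject only to (\ref{side}),
and a scalar $y(\tau,x,\sigma,\theta)$. They define
$$
\hat Z=Z\left[z_*+(v,\ w,\ p/\delta,\ \Gamma/\delta,\ q/\delta,\ \delta h)\right],\qquad\Phi=\Phi_*+\delta y/k.
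$$
The full gradient and the material derivative of $\hat Z$ are
\begin{equation}
\label{DT}
\bD=\bD_*+K\delta(Dh)\p_\theta,\qquad \bT=\bT_*+ak(v\cdot D+w\p_\theta).
\end{equation}
Choose a fixed smooth function $\zeta$ on the circle, supported in $[-\frac1{10},\frac1{10}]$ and equal to $1$ on
$[-\frac1{20},\frac1{20}]$. Choose $\tilde\chi(x)=\OO(1)$, supported in the cubes of half the side and equal to
$1$ on the cubes of a quarter of the side. Put
$$
\chi_2(x,\sigma,\theta)=\tilde\chi(x)\,\zeta(\sigma-\pi/2)\,\zeta(\theta).
$$
On $\operatorname{supp}\chi_2$ we have $\chi=\chi_1=1$, $\cos\theta>\frac12$ and $\mu\cos\theta>1$.
The remaining unknowns $\alpha,\beta,\gamma,r$ have zero mean in $\omega$ and are supported in
$\operatorname{supp}\chi_2$. They define $V,W',Q'$ by
\begin{equation}
\label{V}
\begin{gathered}
V_1=a\alpha,\qquad V\cdot\xi=a\delta^3\beta,\qquad V_3=a\delta^3\gamma,\\
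W'=-\p_\omega^{-1}\bD\cdot V,\qquad Q'=a\lambda\delta^3r.
\end{gathered}
\end{equation}
With $K'=MK$ and with $\omega$ as the new angle, we take
$$
Z'=\left(\hat U+V,\ W',\ \hat P+\hat Q/K,\ Q',\ \Phi\right)\quad\mbox{at}\quad\sigma=k\psi_1,\quad\theta=K\hat\phi.
$$
Under this substitution, $\nabla$ acts as $\bD$, and $\p_t+\hat U\cdot\nabla$ acts as
$\bT+KN_3(\hat Z)\p_\theta$. Put $\Theta=V\cdot\bD V+W'\p_\omega V$. In view of (\ref{errors}) and the
definition of $W'$, the relation $N(Z')\approx0$ follows from the equations
\begin{gather}
\label{mean}
N_1(\hat Z)+\av{\Theta}_\omega\approx0,\qquad N_2(\hat Z)\approx0,\qquad N_3(\hat Z)\approx0,\qquad \bT\Phi\approx0,\\
\label{osc}
\begin{split}
\bT V+V\cdot\bD\hat U+\bD\Phi\,\p_\omega Q'&+\bD Q'/K'+\Theta-\av{\Theta}_\omega\\
&-\nu(\bD+K'\bD\Phi\,\p_\omega)^2V\approx0,
\end{split}\\
\label{pol}
V\cdot\bD\Phi-W'/K'\approx0.
\end{gather}
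We shall solve them by Proposition \ref{iteration} with $\kappa=\delta$ and $d=7$. It suffices to normalize
them so that the linear remainders have coefficients $\OO(\delta)$ and all nonlinear monomials have
coefficients $\OO(\delta^{-6})$.

From the first three equations (\ref{mean}) subtract the negligible $N(Z_*)$, and divide by $a^2k/\delta$,
$ak$ and $a$. We use (\ref{S}), $\delta\p_s=\p_\tau$ and $\xi=e_2+\OO(\delta^2)$. The result is
$L_0(v,w,p,\Gamma,q,h)$, plus linear terms with coefficients $\OO(\delta)$, plus nonlinear terms. The nonlinear
terms from (\ref{S}) have coefficients $\OO(1)$. The monomials of $\Theta$ have coefficients $\OO(a^2K)$,
which become $\OO(\delta^{-3})$. By (\ref{Xi}) and (\ref{DT}), $a^{-1}\bT\Phi$ equals $\p_\tau y+v_3$ up to
linear and quadratic terms with coefficients $\OO(\delta)$.

The linear part of the first three terms of (\ref{osc}) is
$$
\mathcal{L}=\bT_*V+V\cdot kDU_*+K(V\cdot\xi)\p_\theta U_*+\Xi\,\p_\omega Q'.
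$$
We take scalar products of (\ref{osc}) with the basis $e_1,\xi,e_3$. The relations (\ref{bent})--(\ref{Xi}) and
(\ref{V}) give
\begin{equation}
\label{L2}
\begin{aligned}
\frac{e_1\cdot\mathcal{L}}{a\lambda}&=\p_\tau\alpha+\beta\cos\theta+\cdots,\qquad&
\frac{\xi\cdot\mathcal{L}}{a\lambda\delta^3}&=\p_\tau\beta+\mu\alpha+\cdots,\\
\frac{e_3\cdot\mathcal{L}}{a\lambda\delta^3}&=\p_\tau\gamma+\p_\omega r+\cdots,&
\frac{V\cdot\Xi}{a\delta^3}&=\gamma+\cdots,
\end{aligned}
\end{equation}
where the dots are linear terms with coefficients $\OO(\delta)$. Let us check these four formulas.
The first uses $\lambda=a\delta^3K$. For the second, write
\begin{align*}
\xi\cdot\mathcal{L}=\bT_*(V\cdot\xi)&+\left[\xi\cdot(V\cdot kDU_*)-V\cdot\bT_*\xi\right]\\
&+K(V\cdot\xi)(\xi\cdot\p_\theta U_*)+(\xi\cdot\Xi)\p_\omega Q',
\end{align*}
and divide by $a\lambda\delta^3=a^2k\delta^2$. The bracket is $-2akV_1A\p_\sigma h_0+\OO(ak\delta^4)V$,
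which gives $\mu\alpha$ by (\ref{mu}). The next term gives $\OO(aK\delta^4/\lambda)\beta=\OO(\delta)\beta$,
and in the last one $\xi\cdot\Xi=\OO(\delta)$. The third formula holds because the third components of
$V\cdot kDU_*$ and $\p_\theta U_*$ are $\OO(ak\delta^4)V$ and $\OO(a\delta^4)$. The fourth follows from
$V\cdot\Xi=V_3+\OO(\delta)V\cdot\xi+\OO(\delta^5)V$.

After the same divisions, the linear parts of $\bD Q'/K'$ and $W'/K'$ have coefficients $\OO(M^{-1}\delta^{-3})$.
By (\ref{small}), the linear part of the viscous term has coefficients $\OO(\delta^6)$. Both are $\OO(\delta)$.

For the nonlinear terms, (\ref{Xi}) and (\ref{DT}) show that $\bD\Phi-\Xi$ is a polynomial in $h$, $y$ and
their scaled derivatives, with no constant term and with coefficients $\OO(\delta^{-3})$.
Together with $\p_\theta U_*=\OO(a)$, (\ref{small}) and (\ref{V}), this shows that every nonlinear monomial in
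(\ref{osc}) has coefficient $\OO(a^2K)$, and every one in (\ref{pol}) has coefficient $\OO(a\delta^{-3})$.
The divisors are at least $a\lambda\delta^3=a^2K\delta^6$ and $a\delta^3$, respectively. The required bound
$\OO(\delta^{-6})$ follows.

The normalized equations have no constant term, and they respect the side conditions. Indeed, the second
equation in (\ref{mean}) has become $D\cdot v+\p_\theta w\approx0$, whose left-hand side has zero angular mean.
The left-hand sides of (\ref{osc}) and (\ref{pol}) have zero mean in $\omega$ and are supported in
$\operatorname{supp}\chi_2$.

The principal operator consists of $L_0$, the expression $\p_\tau y+v_3$, and the four expressions displayed in (\ref{L2}).
We invert $L_0$ by Lemma \ref{lemma-L0} and then find $y$ by applying $J$. The last two expressions in (\ref{L2})
determine $\gamma$ and $r$. The first two, with right-hand sides $F_1,F_2$, are equivalent to
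$$
\p_\tau^2\alpha-\rho^2\alpha=\p_\tau F_1-F_2\cos\theta,\qquad
\beta=\frac{F_1-\p_\tau\alpha}{\cos\theta},\qquad\rho=\sqrt{\mu\cos\theta}>1,
$$
and are solved by (\ref{Green}). This gives a right inverse. The kernel contains the element of $\delta^7\X$
whose only nonzero components are
$$
\alpha_0=\delta^7\chi_2e^{\rho\tau}\sin\omega,\qquad\beta_0=-\rho\alpha_0/\cos\theta.
$$
Proposition \ref{iteration} now yields a solution of (\ref{mean})--(\ref{pol}) that differs from this element by
$\OO(\delta^8)$ and vanishes for $\tau\leq1-\ell$.

It remains to verify the properties of a layer. After the substitution $\sigma=k\psi_1$, $\theta=K\hat\phi$,
the operators $K^{-1}\p_t$ and $K^{-1}\nabla$ act as combinations of the present scaled derivatives
with $\OO(1)$ coefficients. This is because $\Lambda,k,\lambda\leq K$ and the first derivatives of $\psi_1$ and
$\hat\phi$ in $(t,x)$ are $\OO(1)$. Hence all our estimates hold for the scaled derivatives of generation $j+1$.
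We have $\hat U+V=U+\OO(\delta^2)$, $V=\OO(a\delta^7)$, $W',Q'=\OO(K)$ and $\p_t\Phi\approx-\hat U\cdot\nabla\Phi$.
Moreover,
$$
\nabla\Phi=e_3+\OO(\delta),\qquad
\p_\omega V|_{t=0}=a\delta^7\left(\chi'\cos\omega\,e_1+\OO(\delta)\right),
$$
where $\chi'(x)=\chi_2(x,kx_1,K\hat\phi|_{t=0})$. Since $a\delta^7=a_{j+1}$ and $\delta=\delta_{j+1}^4$,
this proves (\ref{layer1}) and (\ref{layer2}).

Finally, shrink the cubes of the old layer by a factor of $8$. Let $\Sigma$ be the set of their points at which
$kx_1-\pi/2$ and $K\hat\phi|_{t=0}$ both lie within $\frac1{40}$ of $2\pi\mathbb{Z}$.
We have $\nabla\hat\phi=e_2+o(1)$ and $k/\Lambda\to\infty$. Integrating first in $x_2$ and then in $x_1$,
we see that the measure of $\Sigma$ is bounded below independently of $b$. Also, $\chi'=1$ within distance
$1/(100K)$ of $\Sigma$. For a small constant $c'$, the cubes of a grid with side $c'/K$ that meet $\Sigma$
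therefore serve as the cubes of the new layer.
\end{proof}

\medskip

We can now prove part (a) of Theorem \ref{main}. Start from the flow of Lemma \ref{lemma-start} on $[-1/M,0]$.
For $j=0,\dots,n-1$, replace it on $[-\ell/(ak),0]$ by the flow of $Z_*$, and then on $[-\ell/\lambda,0]$ by the flow
of $Z'$. These intervals are nested. Each new flow coincides with the previous one near the left end of its
interval, so the result is smooth. Each of its velocity derivatives is bounded by a power of $b$, and by (\ref{errors}) it solves
(\ref{NSnu}) with negligible errors. Replacing $u$ by $\mathbb{P}u$ is a negligible change that makes it exactly
divergence free. We obtain an exact solution of (\ref{NSnu}) with a force $\tilde g\approx g$, such that
$$
|u|\leq2,\qquad |\nabla u(-1/M)|\leq2M^2.
$$

At $t=0$ this solution is, up to a negligible error, the flow of a layer of generation $n$. The part of its
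cubes on which $\cos(K_n\phi)\geq\frac12$ has measure at least $c>0$. Since $a_n\geq M^{-1/3}$,
(\ref{layer1}) and (\ref{layer2}) give on that part
$$
|\nabla u(0)|\geq\tfrac14a_nK_n\geq M^{n+1}.
$$
Returning to unit viscosity, we obtain a solution on $[0,T]$ with
$$
T=M^{-n-5},\quad |u|^2\leq4M^{2n+8},\quad E(u_0)\leq2M^{2n+12},\quad E(u(T))\geq cM^{4n+10}.
$$
Its force differs from $f$ by a negligible function on $[0,T]$. We extend this difference to $[0,1]$
by Seeley's extension operator \cite{Seeley}, which is bounded in every $C^m$ norm, applied in the variable $t/T$.
This costs only powers of $b$, so the extension is negligible.

Given a large $\E$, take the largest $b$ with $2M^{2n+12}\leq\E$. Then $\E\leq3M^{2n+12}$, conditions
(\ref{class}) and (\ref{force}) hold, and
$$
E(u(T))\geq c\,\E^{2-\frac7{n+6}},\qquad T\leq C\E^{-\frac12+\frac1{2n+12}}.
$$
Part (a) follows if $n$ is chosen so that $7/(n+6)<\varepsilon$.

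For part (b), let $\mathcal{U}_m$ be the set of $f\in\mathcal{F}$ for which there are $\E>m$, $T\leq1$ and a smooth solution
on $[0,T]$ that satisfies (\ref{class}) with strict inequalities and has $E(u(T))>\E^{2-1/m}$.
A smooth solution on a compact time interval persists under small smooth changes of the force and depends
continuously on it in $C([0,T];H^3)$. Hence $\mathcal{U}_m$ is open. It is dense by part (a), applied with
$\E/2$ in place of $\E$ and with $\varepsilon=1/(2m)$. By Baire's theorem, $\bigcap_m\mathcal{U}_m$ is a dense $G_\delta$ set.
On this set the upper limit in (b) is at least $2$, and by (\ref{upper}) it is at most $2$.
This proves Theorem \ref{main}.

\begin{remark}
The perturbation of the force has two roles. It absorbs the remainder in Proposition \ref{iteration},
and it starts each growing mode shortly before that mode is needed. Viscosity would damp the finest
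modes too strongly if they were placed in the initial data. A proof for $f=0$ along these lines would
therefore have to generate them from the flow itself.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AD} D. Albritton and N. De Nitti, ``Sharp bounds on enstrophy growth for viscous scalar
conservation laws'', Nonlinearity {\bf 36} (2023); arXiv:2308.06586.

\bibitem{AB1} L. Alp\"oge and T. Buckmaster, ``Blowup for the Euler equations with smooth forcing'',
preprint (2026).

\bibitem{AB2} L. Alp\"oge and T. Buckmaster, announcement of blow-up for the unforced Navier--Stokes
equations (2026), as described by Q. Chen and Y. Xie in arXiv:2612.03927.

\bibitem{AP} D. Ayala and B. Protas, ``On maximum enstrophy growth in a hydrodynamic system'',
Physica D {\bf 240} (2011), 1553--1563.

\bibitem{Cheverry} C. Cheverry, ``Cascade of phases in turbulent flows'',
Bull. Soc. Math. France {\bf 134} (2006), 33--82.

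\bibitem{CM1} D. C\'ordoba and L. Mart\'inez-Zoroa, ``Blow-up for the incompressible 3D-Euler equations
with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force'', preprint (2023).

\bibitem{CM2} D. C\'ordoba and L. Mart\'inez-Zoroa, ``Finite time singularities of smooth solutions for the
2D incompressible porous media (IPM) equation with a smooth source'', preprint (2024).

\bibitem{DF} C.R. Doering and C. Foias, ``Energy dissipation in body-forced turbulence'',
J. Fluid Mech. {\bf 467} (2002), 289--306.

\bibitem{Grenier} E. Grenier, ``On the nonlinear instability of Euler and Prandtl equations'',
Comm. Pure Appl. Math. {\bf 53} (2000), 1067--1091.

\bibitem{KYP} D. Kang, D. Yun, and B. Protas, ``Maximum amplification of enstrophy in three-dimensional
Navier--Stokes flows'', J. Fluid Mech. {\bf 893} (2020), A22.

\bibitem{LR} Z. Lei and X. Ren, ``A simplified proof of finite-time blowup of Navier--Stokes with smooth
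forcing'', arXiv:2611.41379.

\bibitem{LH} A. Lifschitz and E. Hameiri, ``Local stability conditions in fluid dynamics'',
Phys. Fluids A {\bf 3} (1991), 2644--2651.

\bibitem{LD} L. Lu and C.R. Doering, ``Limits on enstrophy growth for solutions of the three-dimensional
Navier--Stokes equations'', Indiana Univ. Math. J. {\bf 57} (2008), 2693--2727.

\bibitem{MPP} D.W. McLaughlin, G.C. Papanicolaou, and O.R. Pironneau, ``Convection of microstructure and
related problems'', SIAM J. Appl. Math. {\bf 45} (1985), 780--797.

\bibitem{MS} L.D. Meshalkin and Ya.G. Sinai, ``Investigation of the stability of a stationary solution of a
system of equations for the plane movement of an incompressible viscous liquid'',
J. Appl. Math. Mech. {\bf 25} (1961), 1700--1705.

\bibitem{OpenAI} OpenAI, manuscript on finite-time blow-up for the Navier--Stokes equations with smooth
forcing (September 2026).

\bibitem{Pel} D. Pelinovsky, ``Sharp bounds on enstrophy growth in the viscous Burgers equation'',
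Proc. R. Soc. A {\bf 468} (2012), 3636--3648.

\bibitem{Protas} B. Protas, ``Extreme flows: where physics meets mathematically rigorous bounds'',
arXiv:2608.04859.

\bibitem{Seeley} R.T. Seeley, ``Extension of $C^\infty$ functions defined in a half space'',
Proc. Amer. Math. Soc. {\bf 15} (1964), 625--626.

\bibitem{Tao} T. Tao, ``Kolmogorov's power law for turbulence'', blog post, What's new (2014).

\end{thebibliography}

\end{document}
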